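# The Ahlfors measure conjecture fails in every dimension n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge4$, every cocompact arithmetic lattice of simplest type in $\mathrm{Isom}(\mathbb H^n)$ contains a finitely generated subgroup whose limit set is nowhere dense and has positive Lebesgue measure. The critical exponent of this subgroup is strictly smaller than the Hausdorff dimension of its limit set. The same construction shows that all these lattices have undecidable subgroup membership problem. The proofs adapt the method by which H. Sun showed that such lattices are not LERF.

## 1. Introduction

For a discrete group $H<\mathrm{Isom}(\mathbb H^n)$, write $\Lambda(H)\subset S^{n-1}$ for its limit set and $\delta(H)$ for its critical exponent. The Ahlfors measure conjecture [Ah1] asserts that if $H$ is finitely generated, then $\Lambda(H)$ either has measure zero or is the whole sphere. It is usually stated with the addendum that in the second case $H$ acts ergodically.

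### Previous results

The statement holds for geometrically finite groups in all dimensions, by Ahlfors's argument [Ah2]. For $n=3$, the original setting, it follows from Canary's work [Ca] and the tameness theorem of Agol [Ag1] and Calegari–Gabai [CG]. Combined with Bishop–Jones [BJ], this also gives $\delta(H)=\dim\Lambda(H)$ for every finitely generated nonelementary $H<\mathrm{Isom}(\mathbb H^3)$.

For $n\ge4$, Kapovich and Potyagailo [KP] showed that Ahlfors's *finiteness* theorem fails. To my knowledge the *measure* problem has remained open in every dimension $n\ge4$; see [Kap, §10] for a survey of these questions. The closest result I know is in complex hyperbolic geometry: there is a finitely generated discrete subgroup of $\mathrm{PU}(2,1)$ that acts non-ergodically, but its limit set is the whole sphere [Kap, Theorem 10.13]. The recent exotic real hyperbolic groups of Ray [Ra] lie in convex cocompact groups of infinite covolume, so their limit sets are null.

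### New results

Throughout, $n\ge4$ and $\Gamma<\mathrm{Isom}(\mathbb H^n)$ is any cocompact arithmetic lattice of simplest type. Such lattices exist in every dimension.

**Theorem A.** *The lattice $\Gamma$ contains finitely generated torsion-free subgroups $H$ and $H^+$ with the following properties.*

1. *$\Lambda(H)$ is nowhere dense in $S^{n-1}$ and has positive Lebesgue measure. The convex core of $H\backslash\mathbb H^n$ has compact totally geodesic boundary.*
2. *$\Lambda(H^+)=S^{n-1}$, and $H^+$ does not act ergodically on $S^{n-1}$.*
3. *Both groups have critical exponent strictly less than $n-1$, which is the Hausdorff dimension of their limit sets.*

Thus the measure conjecture, its ergodicity addendum, and the Bishop–Jones equality all fail in every dimension $n\ge 4$.

**Theorem B.** *The lattice $\Gamma$ contains a finitely generated subgroup with undecidable membership problem. In particular, the distortion of this subgroup is not bounded by any computable function.*

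A finitely presented LERF group has decidable membership problem. So Theorem B strengthens, for these lattices, Sun's theorem that they are not LERF [Su1, Su2]. The dimension bound is sharp, since membership is decidable in 3-manifold groups [FW].

Undecidability was known for specially constructed hyperbolic groups [Ri], and certain small cancellation groups embed convex cocompactly in $\mathrm{Isom}(\mathbb H^d)$ for some large $d$ [DH]. Theorem B instead concerns prescribed lattices, starting in dimension four.

I do not claim that any of the subgroups is finitely presented.

### The method

Sun [Su1] uses virtual retractions to modify a fibred cohomology class so that it has different divisibilities on two boundary pieces. He then glues fibre subgroups around a cycle, and the mismatch obstructs separability. This mismatch is the *spirality* of Rubinstein–Wang [RW] and Liu [Li].

We use the mismatch geometrically. An infinite cyclic cover of a compact manifold looks coarsely like $\mathbb Z$. Gluing a face of period $p$ to a face of period $q>p$ joins level $pt$ to level $qt$. This has two effects:

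- It creates exponential expansion, so Brownian motion escapes to infinity.
- It singles out level $0$, so one boundary face can stay compact while all the others merge into finitely many.

Reflecting in those finitely many faces gives $H$. Other gluing rules simulate a counter machine.

The passage from a spectral gap to positive measure follows an idea of Bishop–Jones [BJ]. Separating hyperplanes by congruences goes back to Millson [Mi]. Encoding machines by arithmetic progressions is due to Conway [Co]. Kazachkov [Kaz] recently used such an encoding for membership in right-angled Artin groups.

## 2. Tools

A *character* is a homomorphism to $\mathbb Z$. If $G$ acts on a space, $G_Z$ denotes the stabilizer of a subset $Z$. A character *vanishes on $Z$* if it vanishes on $G_Z$, and is *nonzero on $Z$* otherwise.

### The lattice

Let $K\ne\mathbb Q$ be a totally real number field with ring of integers $\mathcal O$. Consider the form
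$$\langle x,y\rangle=\sum_{i=0}^n a_ix_iy_i,\qquad a_i\in\mathcal O,\quad a_0<0<a_1,\dots,a_n,$$
and assume it is positive definite at every other real place of $K$. Put $L=\mathcal O^{n+1}$, with standard basis $e_0,\dots,e_n$, and $L^*=\{x\in K^{n+1}:\langle x,L\rangle\subset\mathcal O\}$.

Let $\Gamma_0$ be the group of $\mathcal O$-linear isometries of $L$ preserving each sheet of the hyperboloid. After conjugation, $\Gamma$ is commensurable with such a group $\Gamma_0$.

The hyperbolic group $\Gamma_0$ is *cubulated*, meaning that it acts geometrically on a CAT(0) cube complex [BHW]. So are its quasiconvex subgroups. Cubulated hyperbolic groups are virtually special [Ag3]. Hence their quasiconvex subgroups are separable [HW], and they are virtually RFRS [Ag2].

### Standard geometric facts

**(G1)** Suppose a group acts properly and cocompactly and permutes a locally finite family of nonempty closed sets. Then there are finitely many orbits, and each stabilizer acts cocompactly on its set.

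**(G2)** There are constants $R_0,\kappa$ with the following property. Consider a broken geodesic in $\mathbb H^n$ with right angles, all of whose segments other than the first and last have length at least $R_0$. The first and last may be degenerate. Then it is within Hausdorff distance $\kappa$ of the geodesic joining its endpoints. If it has an interior segment, its endpoints are distinct.

### Retractions

We use the following case of a theorem of Shepherd [Sh, Theorem 1.6].

> Let $D,A$ be quasiconvex subgroups of a cubulated hyperbolic group $G$, such that all conjugates of $A$ meet $D$ trivially. Then there are a finite-index normal subgroup $G'\lhd G$ and a homomorphism $r:G'\to D$ that is the identity on $D\cap G'$ and is trivial on $G'\cap gAg^{-1}$ for all $g\in G$.

**Lemma 2.1.** *The same holds with $A$ replaced by finitely many quasiconvex subgroups $A_1,\dots,A_s$, all of whose conjugates meet $D$ trivially.*

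*Proof.* The group $G*F(t_1,\dots,t_s)$ is hyperbolic and cubulated. Let $A$ be generated by the subgroups $t_iA_it_i^{-1}$. By normal forms, $A$ is their free product and is undistorted, hence quasiconvex. Also, every element of $A$ that is conjugate into $G$ is conjugate into some $A_i$.

Elements of $G$ that are conjugate in the free product are conjugate in $G$. Thus all conjugates of $A$ meet $D$ trivially. Apply Shepherd's theorem in the free product and restrict to $G$. ∎

### Fibring

Write $\mathcal D(G)$ for the Linnell skew field, and $\widehat{\mathbb QG}^{\psi}$ for the Novikov ring of $\psi$. We use Kielak's theorem [Ki, Theorem 5.2] in the following form.

> Let $G$ be finitely generated and RFRS. Let $C_*$ be a complex of finitely generated free $\mathbb QG$-modules with $H_j(\mathcal D(G)\otimes C_*)=0$ for $j\le1$. Then there are a finite-index subgroup $G'$ and a nonempty open set $U\subset H^1(G';\mathbb R)$, invariant under nonzero scalars, such that $H_j(\widehat{\mathbb QG'}^{\psi}\otimes_{\mathbb QG'}C_*)=0$ for $j\le1$ and all $\psi\in U$.

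We also use the criterion of Bieri–Neumann–Strebel and Sikorav (see [Ki, §3] or [Fi, Theorem 5.3]). A nonzero character $\psi$ of a finitely generated group $A$ has finitely generated kernel if $H_1(A;\widehat{\mathbb QA}^{\pm\psi})=0$ for both signs.

**Lemma 2.2.** *Let $G$ be a torsion-free cubulated hyperbolic group. Let $A_1,\dots,A_s$ be infinite quasiconvex subgroups with $b_1^{(2)}(A_i)=0$. Then some finite-index subgroup $G'$ has a character $\psi$ whose restriction to every $G'\cap gA_ig^{-1}$, $g\in G$, is nonzero and has finitely generated kernel.*

*Proof.* Pass to a finite-index RFRS subgroup. Its intersections with the conjugates of the $A_i$ form finitely many conjugacy classes and satisfy the same hypotheses. So we may assume $G$ is RFRS.

Let $F^i_*$ be a finite free $\mathbb QA_i$-resolution of $\mathbb Q$, and put
$$C_*=\bigoplus_i\mathbb QG\otimes_{\mathbb QA_i}F^i_*.$$
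The complex $\mathcal D(A_i)\otimes F_*^i$ has no homology in degrees $0$ and $1$, because $b_0^{(2)}(A_i)=b_1^{(2)}(A_i)=0$. Extension of scalars from $\mathcal D(A_i)$ to $\mathcal D(G)$ is exact, so Kielak's theorem applies. Choose an integral $\psi\in U$.

Over $\mathbb QG'$, the complex $C_*$ splits according to the double cosets $G'gA_i$. For each $A'=G'\cap gA_ig^{-1}$ we obtain
$$H_j(A';\widehat{\mathbb QG'}^{\pm\psi})=0\qquad(j=0,1).$$
The series supported on $A'$ form a direct summand of this coefficient module. Hence $H_j(A';\widehat{\mathbb QA'}^{\pm\psi})=0$ for $j=0,1$.

If $\psi|_{A'}$ were zero, the group in degree $0$ would be $\mathbb Q$. So $\psi|_{A'}\neq0$, and vanishing in degree $1$ shows that its kernel is finitely generated. ∎

## 3. A polyhedron containing a connected family of hyperplanes

Two hyperplanes *cross* if they are distinct and intersect. The *crossing graph* of a family has the hyperplanes as vertices and the crossing pairs as edges. A *face* always has codimension one.

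**Proposition 3.1.** *There are a convex polyhedron $C\subset\mathbb H^n$ and a torsion-free group $G_0<\Gamma_0$ acting cocompactly on $C$, such that:*

1. *Each face has type 1 or 2, and $G_0$ preserves types. Distinct faces of the same type are more than $R_0$ apart. Faces that meet do so orthogonally, in a complete codimension-two subspace called a corner. There is at least one corner.*
2. *The reflection in each face belongs to $\Gamma_0$.*
3. *There is a locally finite $G_0$-invariant family $\mathcal A$ of hyperplanes contained in $C$, each at distance greater than $\kappa$ from every face. Its crossing graph is connected and has an edge.*

The rest of this section proves the proposition.

For a spacelike vector $v$, let $P_v$ be the hyperplane orthogonal to $v$. The hyperplanes $P_v$ with $v\in L$ of a fixed norm $\langle v,v\rangle$ form a locally finite family. We also have the following finiteness property.

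**(F)** *If $u,v\in L$ have prescribed positive norms and $d(P_u,P_v)\le R$, then $\langle u,v\rangle$ has only finitely many possible values.*

Indeed, $\langle u,v\rangle^2\le\cosh^2(R)\langle u,u\rangle\langle v,v\rangle$, and the other conjugates of this algebraic integer are bounded by Cauchy–Schwarz.

Let $m\ge3$ be a rational integer divisible in $\mathcal O$ by all the $a_i$. Then $mL^*\subset L$. For $i=1,2$, put
$$\mathcal U_i=\{u\in e_i+mL^*:\langle u,u\rangle=a_i\}.$$
Call $P_u$, for $u\in\mathcal U_i$, a *wall of type $i$*. Since $\langle L,u\rangle\subset a_i\mathcal O$, the reflection in $P_u$ lies in $\Gamma_0$. The principal congruence subgroup $\Gamma_0(m)$ is torsion-free and preserves each $\mathcal U_i$.

We will repeatedly use the fact that a fixed finite subset of $K\setminus\{0\}$ misses $m\mathcal O$ for all large $m$.

**Lemma 3.2.** *Given $R$, for all large $m$, any two distinct walls at distance at most $R$ have different types and are orthogonal.*

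*Proof.* Let $u\in\mathcal U_i$ and $u'\in\mathcal U_j$ satisfy $d(P_u,P_{u'})\le R$. We have $\langle u,u'\rangle\equiv\langle e_i,e_j\rangle\pmod m$. By (F), equality holds for large $m$.

If $i\ne j$, the walls are orthogonal. In particular, no wall has both types. If $i=j$, then $u-u'$ has norm zero. The form is definite at another place, so $u=u'$. ∎

A *cluster* is a finite set of spacelike vectors of the form
$$\{v_i\}\cup\{v_i+v_j:i\ne j\},$$
where the $v_i$ generate $L$ over $\mathcal O$. There are clusters whose hyperplanes are all arbitrarily close to any given hyperplane. To get one, take the generators $Mv,Mv+e_0,\dots,Mv+e_n$, with $v\in L$ suitable and $M$ large.

However a cluster is divided into two parts, one part generates $L$. Otherwise the parts generate proper submodules $L_1,L_2$. There are then generators $v_i\in L_2\setminus L_1$ and $v_j\in L_1\setminus L_2$, and $v_i+v_j$ lies in neither submodule.

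**Lemma 3.3.** *For each cluster $\mathcal V$ there is a finite set $\mathcal W$ of spacelike vectors, independent of $m$, such that the following holds for all large $m$ and all $g\in\Gamma_0$. If each $gP_v$, $v\in\mathcal V$, is within distance $\kappa$ of some wall, then $gP_w$ is a wall for some $w\in\mathcal W$.*

*Proof.* For each $v$ choose $u_v\in g^{-1}(\mathcal U_1\cup\mathcal U_2)$ with $d(P_{u_v},P_v)\le\kappa$. For some $i$, the set $\mathcal V'=\{v:u_v\in g^{-1}\mathcal U_i\}$ generates $L$.

Put $u=g^{-1}e_i$, and put $c_v=\langle u_v,v\rangle$ for $v\in\mathcal V'$. Then
$$c_v\equiv\langle u,v\rangle\pmod m.\tag{1}$$
By (F), the data $(i,\mathcal V',(c_v))$ range over a finite set independent of $g$ and $m$.

Fix finitely many generators for the module of $\mathcal O$-linear relations $\sum\lambda_vv=0$ on $\mathcal V'$. For each of them, (1) gives $\sum\lambda_vc_v\in m\mathcal O$. So these sums vanish when $m$ is large.

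Thus $v\mapsto c_v$ extends to a linear map $L\to\mathcal O$. It is represented by a vector $w\in L^*$, which belongs to a finite set independent of $g$ and $m$.

By (1), $w-u\in mL^*$. Hence $w\in L$ and
$$\langle w,w\rangle-a_i=\langle w-u,w+u\rangle\in m\mathcal O.$$
For large $m$ this forces $\langle w,w\rangle=a_i$. Therefore $gw\in\mathcal U_i$. ∎

*Proof of Proposition 3.1.* Choose a closed ball $\mathbb B$ such that the $\Gamma_0$-translates of its interior cover $\mathbb H^n$. Let $P$ be a hyperplane through its centre. For each of the finitely many $\gamma\in\Gamma_0$ with $\gamma\mathbb B\cap\mathbb B\ne\emptyset$, choose a hyperplane crossing both $P$ and $\gamma P$.

Crossing is an open condition. We can therefore approximate these hyperplanes by clusters $\mathcal V_0$ and $\mathcal V_\gamma$ so that:

- every hyperplane of $\mathcal V_0$ meets $\mathbb B$;
- every hyperplane of $\mathcal V_\gamma$ crosses every hyperplane of $\mathcal V_0$ and of $\gamma\mathcal V_0$.

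Let $\mathcal W$ be the union of the sets given by Lemma 3.3 for these clusters. Choose $\rho>\operatorname{diam}\mathbb B$ such that $d(x,P_w)<\rho$ for all $x\in\mathbb B$ and $w\in\mathcal W$. Choose $R>\max(R_0,2\rho)$. Finally, fix $m$ large enough for Lemmas 3.2 and 3.3.

Let $C$ be the closure of a component of the complement of the walls, chosen adjacent to $P_{e_1}\cap P_{e_2}$. Let $G_0$ be its stabilizer in $\Gamma_0(m)$. It acts cocompactly by (G1). No third wall meets the intersection of two walls, so (1) and (2) hold.

We claim that
$$C_\rho=\{x\in C: x\text{ is at distance at least }\rho\text{ from every wall}\}$$
is nonempty and connected. A point of $C$ is within distance $\rho$ of at most one wall of type $i$. Let $\pi_i$ push it perpendicularly away from that wall to distance $\rho$, and fix it if there is no such wall. This map is continuous.

The motion stays more than $\rho$ away from all other walls, except possibly those orthogonal to the given wall. The signed distance $s$ to an orthogonal wall satisfies $\sinh s=c\cosh t$, where $c$ is constant and $t$ is the distance from the given wall. So the motion neither crosses nor approaches such a wall. Hence $\pi_2\pi_1$ retracts $C$ onto $C_\rho$, proving the claim.

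Let $I=\{g\in\Gamma_0:g\mathbb B\cap C_\rho\ne\emptyset\}$. For $g\in I$, no $gP_w$ with $w\in\mathcal W$ is a wall. By Lemma 3.3, each of $g\mathcal V_0$ and $g\mathcal V_\gamma$ has a hyperplane at distance greater than $\kappa$ from every wall. Let $\mathcal A_g$ consist of all such hyperplanes, and put $\mathcal A=\bigcup_{g\in I}\mathcal A_g$. This family is locally finite and $G_0$-invariant.

Each $\mathcal A_g$ has a connected crossing graph with an edge. If $g,g'\in I$ and $g\mathbb B$ meets $g'\mathbb B$, then a member of $\mathcal A_g$ crosses a member of $\mathcal A_{g'}$. Since $C_\rho$ is connected, so is the crossing graph of $\mathcal A$.

The union of $\mathcal A$ is connected, misses all walls, and meets a ball $g\mathbb B\subset C$. It therefore lies in $C$. ∎

## 4. Fibred characters with prescribed periods

Call a face of $C$ an *S-face* if it has type 1 and contains a corner. Call all other faces *T-faces*. Distinct faces of the same kind are disjoint, and each corner lies in one face of each kind. We use the same terms in quotients of $C$.

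**Proposition 4.1.** *For each $k\ge1$ there are a finite-index subgroup $G<G_0$, an S-face $S$ and distinct T-faces $T_1,\dots,T_k$ of $X=G\backslash C$, and a polynomial $\Phi\in\mathbb Z[x_1,\dots,x_k]$ with $\Phi(x,\dots,x)\not\equiv0$, such that:*

1. *Each $S\cap T_i$ is a single corner $E_i$. There are S-faces other than $S$, and each of them meets at least two T-faces disjoint from $S$.*
2. *There are a manifold $T$, a boundary component $E$ of $T$, an epimorphism $\alpha:\pi_1T\to\mathbb Z$, and isometries $\varphi_i:(T,E)\to(T_i,E_i)$. The maps $\varphi_j\varphi_i^{-1}$ are induced by elements of $G_0$.*
3. *For all positive integers $p_1,\dots,p_k$ with $\Phi(p_1,\dots,p_k)\ne0$, there is an epimorphism $\chi:G\to\mathbb Z$ with finitely generated kernel that is nonzero on every T-face and satisfies*
$$\chi|_{\pi_1S}=0,\qquad \varphi_i^*\chi=p_i\alpha.$$

*Proof.* By (G1), the stabilizers of faces and of members of $\mathcal A$ act cocompactly on them. These stabilizers are therefore quasiconvex, and they form finitely many conjugacy classes.

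The quotient of a face by its stabilizer is a compact hyperbolic $(n-1)$-manifold with totally geodesic, possibly empty, boundary. So the stabilizer contains an element whose axis is not contained in a corner. Also, the stabilizer of each corner has infinite index in the stabilizer of the face.

**Step 1: a character $\theta$ detecting the T-faces.** For a T-face $F$, choose $z\in(G_0)_F$ whose axis is not contained in a corner. This axis lies in no S-face and in no member of $\mathcal A$. So $\langle z\rangle$ meets all their stabilizers trivially.

Apply Lemma 2.1 with $D=\langle z\rangle$. We get a character of a finite-index normal subgroup that is nonzero on $F$ and vanishes on all S-faces and all members of $\mathcal A$.

Do this for one $F$ in each orbit, and restrict to a common finite-index normal subgroup. Let $\theta$ be a generic integer combination of these characters and their finitely many $G_0$-conjugates. Then $\theta$ is nonzero on every T-face, and vanishes on every S-face and every member of $\mathcal A$.

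**Step 2: a character $\psi$ fibring the hyperplanes.** The stabilizer of $P\in\mathcal A$ is the fundamental group of a closed hyperbolic manifold of dimension $n-1\ge3$. Its first $\ell^2$-Betti number is zero [Lü, Theorem 1.62]. This is where $n\ge4$ is needed.

Apply Lemma 2.2 to these stabilizers, together with an infinite cyclic subgroup of the common stabilizer of one crossing pair from each orbit. We obtain a character $\psi$ of a finite-index subgroup such that:

- its restriction to the stabilizer of each $P\in\mathcal A$ has finitely generated kernel;
- it is nonzero on the common stabilizer of each crossing pair.

**Step 3: a retraction $r$ to a boundary component.** Let $B$ be a component of $\partial C$ containing a corner, and let $D=(G_0)_B$. Let $\mathcal T$ be the graph whose vertices are the faces of $B$ and whose edges are its corners.

Take a path $F_1,\dots,F_s$ in $\mathcal T$ without backtracking, and points $x_0\in F_1$ and $x_s\in F_s$. For $1\le j<s$, let $x_j$ be the orthogonal projection of $x_{j-1}$ to $F_j\cap F_{j+1}$. The broken geodesic $x_0x_1\cdots x_s$ lies in $B$. It has right angles, and its interior segments are longer than $R_0$.

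By (G2), $\mathcal T$ is a tree and $B$ is $\kappa$-quasiconvex. Hence $D$ is quasiconvex. The axis of each nontrivial element of $D$ lies within distance $\kappa$ of $B$, so it lies in no member of $\mathcal A$. Thus $D$ meets the stabilizer of each member of $\mathcal A$ trivially.

By Lemma 2.1, there are a finite-index subgroup $G_1<G_0$ and a homomorphism $r:G_1\to D$ that is the identity on $D\cap G_1$ and kills $(G_1)_P$ for every $P\in\mathcal A$. Shrink $G_1$ so that $\theta$ and $\psi$ are also defined on it. All the stated properties persist in finite-index subgroups.

**Step 4: the manifold $X$.** Choose a corner $\tilde S\cap\tilde T$ of $B$, where $\tilde S$ is the S-face. Choose $g_1,\dots,g_{k+2}\in(G_1)_{\tilde S}$ so that the faces $\tilde T_i=g_i\tilde T$ are distinct.

Face stabilizers are separable. So there is a finite-index normal subgroup $G_2\lhd G_1$ such that:

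- the $\tilde T_i$ lie in distinct $G_2$-orbits;
- every face containing a corner has neighbours in at least three $G_2$-orbits.

Take a finite regular cover of the finite graph $(D\cap G_2)\backslash\mathcal T$ with no cycles of length at most four. It has the form $D'\backslash\mathcal T$, where $D'<D\cap G_2$ has finite index and contains all the vertex stabilizers of $D\cap G_2$. Put
$$G=G_2\cap r^{-1}(D').$$
Then $G\cap D=D'$, and $r$ retracts $G$ onto $D'$.

Let $S,T,T_i$ be the images of $\tilde S,\tilde T,\tilde T_i$ in $X=G\backslash C$, and let $E$ be the image of $\tilde S\cap\tilde T$. There are no 2-cycles in $D'\backslash\mathcal T$, so $S\cap T_i$ is one corner. The face $T_1$ meets S-faces other than $S$. Every S-face other than $S$ meets at least three T-faces. At most one of these meets $S$, because there are no 4-cycles. This proves (1).

Faces of $B$ have the same stabilizers in $G$ as in $G_2$. Each $g_i$ normalizes $G_2$ and preserves $\theta$ under conjugation. Hence $g_i$ induces an isometry $\varphi_i:(T,E)\to(T_i,E_i)$ with
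$$\varphi_i^*\theta=\theta|_{\pi_1T}=\nu\alpha,$$
where $\nu\ge1$ and $\alpha$ is an epimorphism. This proves (2).

**Step 5: the character $\chi$.** Every corner lies in an S-face, so $\alpha$ vanishes on every component of $\partial T$. The graph-of-groups decomposition of $D'$ given by $\mathcal T$ therefore provides characters $\beta_i:D'\to\mathbb Z$ with $\varphi_i^*\beta_i=\alpha$ that vanish on all the other faces of $D'\backslash B$.

For positive integers $p_1,\dots,p_{k+2}$ and a nonzero integer $\lambda$, define
$$\chi=\theta+\sum_{i=1}^{k+2}(p_i-\nu)\,\beta_i\circ r+\lambda(\psi-\psi\circ r).$$
The last term vanishes on $D'$. So $\chi$ vanishes on $S$, and $\varphi_i^*\chi=p_i\alpha$.

On $G_P$, for $P\in\mathcal A$, we have $\chi=\lambda\psi$. In particular, $\chi$ is nonzero on every vertex stabilizer and every edge stabilizer of the crossing graph. Each of the finitely many $G$-orbits of vertices and edges thus splits into finitely many orbits of $\ker\chi$. So $\ker\chi$ acts on a connected graph with finite quotient and finitely generated vertex stabilizers. It follows that $\ker\chi$ is finitely generated.

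For each T-face $F$ of $X$, choose $z_F\in\pi_1F<G$ with $\theta(z_F)\ne0$. Put
$$\Phi_0(x_1,\dots,x_{k+2})=\prod_F\Big(\theta(z_F)+\sum_i(x_i-\nu)\,\beta_i(r(z_F))\Big).$$
Then $\Phi_0(\nu,\dots,\nu)\ne0$. So we can fix distinct primes $p_{k+1},p_{k+2}$ with $\Phi_0(\nu,\dots,\nu,p_{k+1},p_{k+2})\ne0$. Define
$$\Phi(x_1,\dots,x_k)=\Phi_0(x_1,\dots,x_k,p_{k+1},p_{k+2}).$$
If $\Phi(p_1,\dots,p_k)\ne0$, then for all but finitely many $\lambda$ every $\chi(z_F)$ is nonzero. The image of $\chi$ contains two distinct primes, so $\chi$ is onto. This proves (3). ∎

## 5. Gluing along arithmetic progressions

Fix $k$, periods $p_1,\dots,p_k$, and $\chi$ as in Proposition 4.1. A *rule* is a tuple $(i,a;i',a')$, with $1\le i,i'\le k$ and $a,a'\in\mathbb Z$. It imposes the relations
$$a+p_it\ \sim\ a'+p_{i'}t\qquad(t\in\mathbb Z).$$
Its two *ports* are $(i,a\bmod p_i)$ and $(i',a'\bmod p_{i'})$. A finite set of rules is *admissible* if no port occurs twice. Fix an admissible set, and let $\sim$ be the equivalence relation that it generates on $\mathbb Z$.

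Put $N=\ker\chi$ and $\hat X=N\backslash C$. Let $\tau$ be the deck transformation corresponding to $1\in\mathbb Z$. The face $S$ lifts to compact faces $S_j=\tau^jS_0$, for $j\in\mathbb Z$. Let $E_{i,j}\subset S_j$ be the lift of $E_i$. Since $\chi$ is nonzero on every T-face, $\hat X$ has only finitely many T-faces.

Let $\hat T\to T$ be the cover defined by $\alpha$. Index the lifts of $E$ as $\hat E_t$, $t\in\mathbb Z$, using the deck group. Since $\varphi_i^*\chi=p_i\alpha$, for each $a\in\mathbb Z$ the map $\varphi_i$ lifts to an isometry $\varphi_{i,a}$ from $\hat T$ onto a face of $\hat X$, with
$$\varphi_{i,a}(\hat E_t)=E_{i,a+p_it}.\tag{2}$$
This face depends only on the port $(i,a\bmod p_i)$, and different ports give different faces. The corners in (2) are its only corners that lie in any $S_j$.

We construct a manifold $Y$ in two stages.

1. For each rule, glue the corresponding two faces of $\hat X$ by $\varphi_{i',a'}\varphi_{i,a}^{-1}$.
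2. Take two copies of the result. Assign distinct integers $d(F)$ to the T-faces $F$ of $X$ that are disjoint from $S$. Glue the preimage of each such $F$ in the first copy to its preimage in the second copy by $\tau^{d(F)}$.

At a glued corner, two right-angled wedges form a half-space, so the two adjacent S-faces become parts of one face. Thus $Y$ is a connected complete hyperbolic manifold with totally geodesic faces and right-angled corners. From now on, $S_j$ denotes the face in the first copy of $\hat X$.

**Lemma 5.1.** *The group $\pi_1Y$ is finitely generated. For each class $c$ of $\sim$, the union $S_c=\bigcup_{j\in c}S_j$ is a face of $Y$, and so is its counterpart in the second copy. There are only finitely many other faces.*

*Proof.* The space $Y$ is a finite graph of spaces with two vertex groups, both equal to the finitely generated group $N$. So $\pi_1Y$ is finitely generated.

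The statement about $S_c$ follows from (2), since the second stage does not touch any $S_j$. Only finitely many T-faces remain unglued.

Let $F\neq S$ be an S-face of $X$. If $\chi$ is nonzero on $F$, then $F$ has finitely many lifts. Otherwise, denote its lifts in the two copies by $F_j=\tau^jF_0$ and $F_j'$. The face $F$ meets two T-faces disjoint from $S$, with assigned integers $d\ne d'$. So $F_j$ is joined both to $F'_{j+d}$ and to $F'_{j+d'}$. All these lifts therefore lie in at most $|d-d'|$ faces of $Y$. ∎

Since $Y$ is complete and locally convex, its universal cover develops isometrically onto a convex right-angled polyhedron $\tilde Y\subset\mathbb H^n$. This polyhedron is tiled by copies of $C$. Normalize so that $C$ itself is a tile, mapping to the first copy of $N\backslash C$ in the natural way.

Write $\sigma_F$ for the reflection in a face $F$. All gluing maps are induced by elements of $G_0$. So if a tile is parametrized by an isometry $\gamma:C\to\gamma C$, its neighbour across $\gamma F$ is parametrized by $\gamma\sigma_Fg$ for some $g\in G_0$. By induction, all these parametrizations lie in $\Gamma_0$. It follows that $\pi_1Y$ and the reflections in all faces of $\tilde Y$ lie in $\Gamma_0$.

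By Poincaré's polyhedron theorem, these reflections are the standard generators of a right-angled Coxeter group $W$ with strict fundamental domain $\tilde Y$. For a set $\mathcal M$ of faces of $Y$, let $W(\mathcal M)$ be generated by the reflections in the faces lying over $\mathcal M$. Define
$$J(\mathcal M)=W(\mathcal M)\rtimes\pi_1Y<\Gamma_0.$$

**Lemma 5.2.** *If $\mathcal M$ is finite, then $J(\mathcal M)$ is finitely generated. For a face $F$ of $\tilde Y$, we have $\sigma_F\in J(\mathcal M)$ if and only if $F$ lies over a member of $\mathcal M$.*

*Proof.* The group is generated by $\pi_1Y$ and one reflection for each member of $\mathcal M$. For the second statement, $J(\mathcal M)\cap W=W(\mathcal M)$, and no standard Coxeter generator lies in the subgroup generated by the others. ∎

## 6. Proof of Theorem A

### The groups

Take $k=4$. The polynomial $\Phi(p,p\ell,p\ell,p\ell)$ in the variables $p,\ell$ is nonzero, as one sees by setting $\ell=1$. Choose integers $p,\ell\ge2$ at which it does not vanish, and put $q=p\ell$.

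Use the periods $(p,q,q,q)$ and the rules
$$(1,0;2,0),\qquad(3,a;4,a+1)\ \ (1\le a\le q-2),\qquad(3,q-1;4,q+1).$$
These rules are admissible. The first says that $pt\sim qt$. The others join each non-multiple of $q$ to the next non-multiple of $q$.

Every nonzero multiple of $q$ is equivalent to a nonzero integer of smaller absolute value, while $0$ is related only to itself. So the classes are exactly
$$\{0\}\qquad\text{and}\qquad\mathbb Z\setminus\{0\}.$$
By Lemma 5.1, $Y$ has finitely many faces, and one of them is the compact face $S_0$. Put
$$J^+=J(\text{all faces}),\qquad J=J(\text{all faces except }S_0).$$

Let $\Gamma'=\Gamma\cap\Gamma_0(m)$, and define
$$H^+=J^+\cap\Gamma',\qquad H=J\cap\Gamma'.$$
These groups are torsion-free. They have finite index in $J^+$ and $J$ respectively, so they are finitely generated. Write $M^+=H^+\backslash\mathbb H^n$ and $M=H\backslash\mathbb H^n$.

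### A spectral gap

Let $\lambda_0$ denote the bottom of the $L^2$-spectrum of the Laplacian.

**Lemma 6.1.** $\lambda_0(M)\ge\lambda_0(M^+)>0$.

*Proof.* Choose $y_0$ in the interior of the first copy of $\hat X$, and put $y_j=\tau^jy_0$. These points form a separated net in $Y$.

The distances $d(y_j,y_{j+1})$ are bounded. So are the distances $d(y_{pt},y_{qt})$, because $S_{pt}$ touches $S_{qt}$. Approximating $j$ by a multiple of $p$, we find a constant $b$ with
$$d(y_j,y_{\ell j})\le b,\qquad d(y_j,y_{\ell j+1})\le b\qquad(j\in\mathbb Z).$$
The maps $j\mapsto\ell j$ and $j\mapsto\ell j+1$ are injective and have disjoint images. So the $b$-neighbourhood of a finite set of net points contains at least twice as many net points.

The map $M^+\to J^+\backslash\mathbb H^n=Y$ is an orbifold covering of some finite degree $d$. The preimage of the net is a separated net in $M^+$. By path lifting, the $sb$-neighbourhood of a finite subset $Z$ of this net contains at least $2^s|Z|/d$ net points. Taking $2^s\ge2d$ shows that this net has positive isoperimetric constant.

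The manifold $M^+$ covers the closed manifold $\Gamma'\backslash\mathbb H^n$, so it has bounded geometry. For such manifolds, the Cheeger constant is positive if and only if that of a net is positive [Kan, §4]. Cheeger's inequality now gives $\lambda_0(M^+)>0$. Finally, $\lambda_0$ does not decrease on passing to a cover. ∎

For a hyperbolic manifold whose group has critical exponent $\delta\ge(n-1)/2$, one has $\lambda_0=\delta(n-1-\delta)$ [Sul]. Hence
$$\delta(H)\le\delta(H^+)<n-1.\tag{3}$$

**Lemma 6.2.** *Let $Z$ be a compact subset of a complete hyperbolic manifold with $\lambda_0>0$. Let $h_Z(x)$ be the probability that Brownian motion started at $x$ ever hits $Z$. Then $h_Z\in L^2$. In particular, $h_Z$ has infimum zero on every set of infinite volume.*

*Proof.* Let $Z'$ be the closed 1-neighbourhood of $Z$. The expected total time spent in $Z'$, as a function of the starting point, is
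$$f=\int_0^\infty e^{t\Delta}\mathbf 1_{Z'}\,dt.$$
It satisfies $\|f\|_2\le\lambda_0^{-1}\|\mathbf 1_{Z'}\|_2$. On $Z$ we have $f\ge c>0$, where $c$ is the expected exit time from a unit ball in $\mathbb H^n$, starting at its centre. The strong Markov property gives $f\ge c\,h_Z$ everywhere. ∎

### The limit sets

Let $\tilde V=J\cdot\tilde Y$. It is a connected union of chambers of $W$.

A point of $\tilde Y$ that lies in no face over $S_0$ is interior to $\tilde V$. Faces over $S_0$ are pairwise disjoint. Any other face meeting one of them is orthogonal to it and has its reflection in $J$. So near each point of a face over $S_0$, the set $\tilde V$ is a half-space.

Therefore $\tilde V$ is convex, and its boundary is a nonempty disjoint union of hyperplanes. The quotient $V=H\backslash\tilde V\subset M$ has infinite volume. Its boundary is compact and totally geodesic, being a finite orbifold cover of $S_0$.

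We claim that
$$\Lambda(H)=\partial_\infty\tilde V.$$
The inclusion $\subset$ follows from invariance. For the converse, $N$ is a nontrivial normal subgroup of $G$, and $G$ acts cocompactly on $C$. So every point of $C$ is uniformly close to the axis of an element of $N$. Now $\tilde V$ is a union of tiles $\gamma C$ with $\gamma N\gamma^{-1}<J$. Hence $\tilde V$ lies in a bounded neighbourhood of the convex hull of $\Lambda(J)=\Lambda(H)$. This proves the claim.

The same argument applied to $J^+\cdot\tilde Y=\mathbb H^n$ gives $\Lambda(H^+)=S^{n-1}$.

Since $\tilde V$ is bounded by complete hyperplanes, it is the convex hull of its ideal boundary. So $V$ is the convex core of $M$. Since $\tilde V$ lies in a half-space, $\Lambda(H)\ne S^{n-1}$. A limit set that is not the whole sphere is nowhere dense.

By Lemmas 6.1 and 6.2, some $x\in V$ has $h_{\partial V}(x)<1$. So Brownian motion in $\mathbb H^n$, started at a lift of $x$, stays in $\tilde V$ forever with positive probability. Brownian motion converges almost surely to a point of $S^{n-1}$, and the law of that point is the visual measure. Therefore $\partial_\infty\tilde V=\Lambda(H)$ has positive Lebesgue measure. This proves part (1).

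### Non-ergodicity

Choose a continuous function $\eta:\hat X\to\mathbb R$ with $\eta\circ\tau=\eta+1$. It is proper. By periodicity, each of the finitely many gluing maps $\iota$ satisfies
$$\eta\circ\iota=c_\iota\,\eta+O(1)$$
for some $c_\iota>0$. So points with large $|\eta|$ are glued only to points where $\eta$ has the same sign.

It follows that the complement of some compact subset of $Y$ is a disjoint union of two open sets of infinite volume. Pulling back, we get a compact set $Z\subset M^+$ with $M^+\setminus Z=O_1\sqcup O_2$, where both $O_i$ are open and have infinite volume.

Let $u(x)$ be the probability that Brownian motion started at $x$ eventually stays in $O_1$. This is a bounded harmonic function. Lemma 6.2 gives points $x_i\in O_i$ with $h_Z(x_i)<1/2$. Then $u(x_1)>1/2>u(x_2)$.

The lift of $u$ to $\mathbb H^n$ is therefore the Poisson integral of a nonconstant $H^+$-invariant element of $L^\infty(S^{n-1})$. This proves part (2). Part (3) follows from parts (1) and (2) and inequality (3). ∎

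## 7. Proof of Theorem B

By Minsky's theorem [Min, Chapter 14], there is a deterministic two-counter machine with states $0,\dots,h$, where $0$ is the halting state, for which the set
$$\{x\ge0:\text{the run from }(1;x,0)\text{ reaches }(0;0,0)\}$$
is undecidable. Here $(s;x,y)$ denotes state $s$ with counter values $x,y$. Each state $s\ne0$ has one instruction, referring to a counter $c=c(s)\in\{1,2\}$, of one of two forms:

- **Increment.** Add one to counter $c$ and go to $s'$.
- **Test.** If counter $c$ is positive, subtract one and go to $s'$. Otherwise go to $s''$.

Apply Proposition 4.1 with $k=4h$. Reserve four indices for each state $s\neq0$: one with period $p$ and three with period $p\ell_{c(s)}$. This substitution turns $\Phi$ into a polynomial in $p,\ell_1,\ell_2$. It is nonzero, as one sees by setting $\ell_1=\ell_2=1$. Choose $p>h$ and distinct primes $\ell_1,\ell_2$ at which it does not vanish.

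For an increment at state $s$, use the rule
$$s+pt\ \longmapsto\ s'+p\ell_ct.$$
For a test, use the rules
$$s+p\ell_ct\ \longmapsto\ s'+pt,$$
$$s+pb+p\ell_ct\ \longmapsto\ s''+pb+p\ell_ct\qquad(0<b<\ell_c).$$
The first test rule uses two of the indices reserved for $s$. The remaining test rules use distinct ports at the other two indices. So the set of rules is admissible.

The progressions on the left are pairwise disjoint, so the rules define a partial function $f:\mathbb Z\to\mathbb Z$. Two integers are equivalent under $\sim$ exactly when their forward $f$-orbits meet.

Encode $(s;x,y)$ by the integer $s+p\,\ell_1^x\ell_2^y$. On these integers, $f$ performs one step of the machine. The configuration $(0;0,0)$ has code $p$, where $f$ is undefined. Thus
$$1+p\ell_1^x\sim p\iff\text{the run from }(1;x,0)\text{ reaches }(0;0,0).$$
So the equivalence class $[p]$ is an undecidable set of integers.

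Construct $Y$ from these rules, and put $J=J(\{S_{[p]}\})$. By Lemma 5.2, $J$ is finitely generated. Let $\sigma\in\Gamma_0$ be the reflection in a face of $C$ lying over $S_0$, and choose $g\in G$ with $\chi(g)=1$. Then $g^j\sigma g^{-j}$ is the reflection in a face of $\tilde Y$ lying over $S_{[j]}$. By Lemma 5.2,
$$g^j\sigma g^{-j}\in J\iff j\sim p.$$
Hence membership in $J<\Gamma_0$ is undecidable.

The group $J\cap\Gamma$ has finite index in $J$, so it is finitely generated. Let $\gamma_1,\dots,\gamma_s$ be left coset representatives. An element $\gamma\in\Gamma_0$ lies in $J$ exactly when some $\gamma_i^{-1}\gamma$ lies in $J\cap\Gamma$. One can decide membership in the finite-index subgroup $\Gamma\cap\Gamma_0$ of $\Gamma_0$, and rewrite its elements in generators of $\Gamma$. So membership in $J\cap\Gamma<\Gamma$ is undecidable as well.

Finally, $\Gamma$ has solvable word problem, so a computable bound on the distortion of $J\cap\Gamma$ would decide membership. No such bound exists. ∎
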